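# The Bogomolny Equation on $\mathbb R^3$ with a Knot Singularity: Recovering the Knot from the Moduli Space

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction and set-ups
2. Behaviors of a solution near the knot and far from its core
3. The linear theory
4. The moduli space as a manifold
5. Monopoles far from the knot
6. Monopoles close to the knot
7. The topology of the moduli space

## Abstract

Sun [S] began the study of the Bogomolny equation on $\mathbb R^3$ with a monodromy singularity along a knot $K$, hoping that its moduli spaces would be useful in knot theory. For monodromy $\gamma\ne\frac14$ he set up a Fredholm theory and constructed solutions of large mass from monopoles placed far from $K$. The smoothness of the moduli space, its global structure and its dependence on $K$ were left open. The wish to extract topology from monopole moduli spaces goes back to Floer [Fl] and Braam [Br].

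We determine the whole moduli space of finite energy solutions of charge one and large mass. For every knot and every $\gamma\in(0,\frac12)$, including $\frac14$, it is the $0$-surgery on the connected sum of $K$ with its reverse, with two points removed. It therefore detects the unknot, and it determines every prime knot up to mirror image.

The picture is as follows. Along the knot the Higgs field is parallel to the axis of the monodromy. When the monopole is far from $K$, the two point in the same or in opposite directions, and this gives two copies of the knot exterior. A monopole pushed into the knot splits into two pieces, of charges $2\gamma$ and $1-2\gamma$. The pieces travel around the knot and recombine in the other copy. For smooth monopoles with cyclic symmetry, a similar splitting along the axis is known from [AH] and [HMM].

Section 2 proves estimates that are uniform in the mass. Holonomy singularities were analyzed by Sibner and Sibner [SS], Kronheimer and Mrowka [KM] and Råde [R]. The decay of smooth monopoles is due to Jaffe and Taubes [JT], and their large mass limits were studied by Fadel and Oliveira [FO] and Fadel [Fa]. We prove the versions we need directly.

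Sections 3 and 4 show that in every charge the linearization has zero cokernel once the mass is large. This is the finite energy, large mass counterpart of the vanishing that Sun suspected. The model case uses Hitchin's holomorphic description of the equation [H].

Section 5 identifies the two knot exteriors, following the outline of Donaldson's collar theorem [D1]. Its existence step is a gluing argument of the kind used in [JT], [O] and [S].

Section 6 shows that the integral of the Higgs field along the knot has no critical point on the rest of the moduli space. This avoids any classification of the fractional monopoles. Section 7 computes the gluing map and draws the conclusions about knots.

We work with finite energy, which is stronger than the weighted condition in [S], and we use no result of [S]. Small masses, and the topology of the moduli space in higher charge, are not treated.

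## 1. Introduction and set-ups

### 1.1 The equation and the main results

Identify $su(2)$ with $\mathbb R^3$ so that the bracket is the cross product. For a unit vector $e$, the matrix $\exp(te)$ then has eigenvalues $e^{\pm it/2}$. The Bogomolny equation for $\Psi=(A,\Phi)$ is
$$V(\Psi)=*F_A-d_A\Phi=0 .$$
For $\psi=(a,\phi)$ we have $V(\Psi+\psi)=V(\Psi)+L\psi+Q(\psi,\psi)$, where $Q$ is pointwise bilinear and
$$L\psi=*d_Aa+[\Phi,a]-d_A\phi,\qquad L^*b=(*d_Ab-[\Phi,b],\,-d_A^*b).$$
Infinitesimal gauge transformations are given by $D\xi=(d_A\xi,[\Phi,\xi])$. We have $LD\xi=[V(\Psi),\xi]$ and $D^*\psi=d_A^*a-[\Phi,\phi]$.

Fix a smooth oriented knot $K$ in Euclidean $\mathbb R^3$ and a number $\gamma\in(0,\frac12)$.

**Definition 1.1.** A *monopole* of monodromy $\gamma$ and mass $M>0$ is a smooth solution on the trivial $SU(2)$-bundle over $\mathbb R^3\setminus K$ such that:

- $F_A\in L^2$, and $|\Phi|\to M$ at infinity;
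- the trace of the holonomy around the meridian circles of radius $r$ tends uniformly to $2\cos2\pi\gamma$ as $r\to0$.

Its *charge* is $k=(4\pi M)^{-1}\int|F_A|^2$. The moduli space $\mathcal M_k=\mathcal M_k(K,\gamma,M)$ is the space of monopoles of charge $k$, with the $C^\infty_{loc}$ topology, divided by all smooth maps $\mathbb R^3\setminus K\to SU(2)$.

Let $K^r$ be $K$ with its orientation reversed, and let $S^3_0(J)$ be the $0$-surgery on a knot $J$.

**Theorem 1.2.** *For all sufficiently large $M$, the space $\mathcal M_1(K,\gamma,M)$ is a smooth $3$-manifold diffeomorphic to $S^3_0(K\#K^r)$ with two points removed.*

**Corollary 1.3.** *Two knots $K,K'$ have diffeomorphic charge one moduli spaces at large mass if and only if the prime summands of $K$, as unoriented knots with multiplicity, are those of $K'$ or those of the mirror image of $K'$. In particular the moduli space detects the unknot, and determines each unoriented prime knot up to mirror image.*

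The smooth structure comes from the next theorem. The spaces $\mathbb H$ and $\mathbb L$ are defined in subsection 3.1.

**Theorem 1.4.** *For every $k\ge1$ there is an $M_0(K,\gamma,k)$ such that, for $M\geq M_0$, the operator $L:\mathbb H\to\mathbb L$ is surjective at every point of $\mathcal M_k$. Every component of $\mathcal M_k$ is then a finite dimensional smooth manifold.*

### 1.2 The ambient space

We rescale so that the mass is $1$ and the knot is $\Gamma=MK$, with $M$ large. To include limits, we also allow $\Gamma$ to be a translate of $MK$, an oriented line, or the empty set. Definition 1.1 makes sense in all these cases. Put $\nu=2\gamma$.

Unless stated otherwise, a constant $C$ depends only on $K$, $\gamma$ and an upper bound for the charge. The norm $\|\cdot\|$ is the $L^2$ norm, $\nabla=\nabla_A$, $F=F_A$ and $\Delta=\sum\nabla_j^2$.

Let $\rho=\min\{1,\operatorname{dist}(\cdot,\Gamma)\}$. Near $\Gamma$ we use coordinates $(s,\rho,\theta)$, where $s$ is arclength and $\theta$ is measured from the Seifert framing. Their geometry is bounded independently of $M$. The length of $\Gamma$ inside any ball of radius $r$ is at most $Cr$. So for $\Gamma'\subset\Gamma$,
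$$\int_{\Gamma'}|x-y|^{-2}\,ds(x)\le C/\operatorname{dist}(y,\Gamma').\tag{1.5}$$

Let $H^1_A$ be the space of sections $u$ on $\mathbb R^3\setminus\Gamma$ with $u,\nabla u\in L^2$. Truncation and logarithmic cut-off functions show that $C_c^\infty(\mathbb R^3\setminus\Gamma)$ is dense in $H^1_A$ and in $H^1(\mathbb R^3)$. We will use two consequences without comment.

- An identity between distributions in $H^{-1}_{loc}$ that holds off $\Gamma$ holds across $\Gamma$.
- The same is true of $\Delta u=g$ and $\Delta u\ge g$ for $u\in H^1_{loc}$ and $g\in L^1_{loc}$.

For a unit section $e$ of the adjoint bundle, $A^e=A-[e,d_Ae]$ is a $U(1)$-connection preserving $e$. Its curvature is $\Omega^ee$, where $\Omega^e$ is 't Hooft's closed $2$-form
$$\Omega^e=\langle F,e\rangle-\kappa,\qquad \kappa=\tfrac12\langle e,[d_Ae\wedge d_Ae]\rangle,\qquad|\kappa|\le\tfrac12|d_Ae|^2.\tag{1.6}$$
Its holonomies are $\exp(-te)$, with *holonomy angle* $t\in\mathbb R/4\pi\mathbb Z$.

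### 1.3 Standard results that we use

**Interior regularity** ([U], [DK]). There is an $\epsilon_0>0$ such that a solution on $B_r$ with $r\int|F|^2\le\epsilon_0$ satisfies $|\nabla^jF|\le C_jr^{-3/2-j}\|F\|$ on $B_{r/2}$. Solutions with locally uniform bounds on $\Phi$ and $F$ subconverge smoothly modulo gauge. An $H^1_{loc}$ solution is gauge equivalent to a smooth one, and $H^1_{loc}$ convergence of solutions implies smooth local convergence modulo gauge.

**The standard monopole** ([D2], [T], [AH]). If $\Gamma=\emptyset$, every monopole of charge one is gauge equivalent to a translate of the spherically symmetric Prasad–Sommerfield solution. For this solution, the $L^2$ kernel of $(L,D^*)$ is spanned by $D\Phi$ and the translations $(\iota_vF,\nabla_v\Phi)$, $v\in\mathbb R^3$.

## 2. Behaviors of a solution near the knot and far from its core

### 2.1 The statement of the estimates

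Let $\Psi$ be a monopole of charge $k>0$. We will see that $|\Phi|$ extends continuously over $\Gamma$. Define the *core* $Z$, and two functions measuring the distance to it, by
$$Z=\{|\Phi|\le\tfrac12\},\qquad r_Z=\operatorname{dist}(\cdot,Z),\qquad \omega=(1+r_Z)^{-1}.$$

**Proposition 2.1.** *There are constants $r_1>0$ and $\alpha\in(0,\frac12)$ with the following properties.*

*(1) $|\Phi|\le1$. The core is nonempty and is covered by at most $C$ unit balls. Each point of $Z$ has energy at least $C^{-1}$ within distance $C$.*

*(2) On the tube $N=\{0<\rho<r_1\}$, the holonomy around the meridian circle through each point is $\exp(-t\sigma)$, with $0<t<2\pi$ and $|\sigma|=1$. We have*
$$\begin{gathered}1-|\Phi|\le C\omega,\qquad|\nabla^jF|+|\nabla^{j+1}\Phi|\le C_j\,\omega^2\rho^{\alpha-1-j},\\ |[\sigma,\Phi]|+|\nabla\sigma|+\rho|\nabla^2\sigma|\le C\omega^2\rho^\alpha .\end{gathered}\tag{2.2}$$
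*On each meridian circle, the derivative $\nabla^\sigma_\theta$ of $A^\sigma$ along $\partial_\theta$ is invertible on sections $\xi\perp\sigma$, and*
$$\oint|\xi|^2\le C\oint|\nabla^\sigma_\theta\xi|^2.\tag{2.3}$$

*(3) If $Z\subset B_R(0)$, then $\|d(|\Phi|+k/|\cdot|)\|_{L^2(B_1(x))}\le C_R|x|^{-3}$ for $|x|\geq 2R+2$.*

*(4) If $\Gamma$ is a knot or is empty, then $k\in\mathbb Z$. If $\Gamma$ is a line, let $\varepsilon_\pm$ be the signs of $f=\langle\sigma,\Phi\rangle$ at its two ends. Then $k\in\frac\nu2(\varepsilon_--\varepsilon_+)+\mathbb Z$.*

By (2.2), the functions $f$ and $|\Phi|$ are uniformly Hölder continuous, and $|f|=|\Phi|$ on $\Gamma$. For every $\delta>0$ and $u\in H^1_A$ we also have
$$\|\rho^{\delta-1}u\|\le C_\delta\|u\|_{H^1_A},\qquad\|\omega\rho^{\delta-1}u\|\le C_\delta\|\nabla u\|.\tag{2.4}$$
The first inequality follows from the Sobolev embedding on normal discs. The second follows by applying the first to $\omega u$, since (1) and Hardy's inequality give $\|\omega u\|\le C\|\nabla u\|$.

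The next two subsections prove the proposition.

### 2.2 Near the knot

Since $\Delta\Phi=0$, the function $|\Phi|$ is subharmonic off $\Gamma$. Its gradient is in $L^2$, so it lies in $H^1_{loc}(\mathbb R^3)$ and is subharmonic everywhere. Hence $|\Phi|\le1$. The function $w=1-|\Phi|^2$ satisfies $-\Delta w=2|F|^2$, so
$$w(x)=\frac1{2\pi}\int\frac{|F(y)|^2}{|x-y|}\,dy.\tag{2.5}$$
Thus $\int_{B_r}|F|^2\le2\pi r$ for every ball, and interior regularity gives
$$|\nabla^jF|(x)\le C_j\rho^{-3/2-j}\|F\|_{L^2(B_{\rho/4}(x))}\le C_j\rho^{-1-j}.\tag{2.6}$$

Let $F^*(x)\le C/\rho$ be the supremum of $|F|+\rho|\nabla F|$ on the meridian circle through $x$. The holonomy around this circle is parallel in the direction $\partial_\theta$. Its derivatives along $\partial_s$ and $\partial_\rho$ are integrals of the curvature around the circle. So its first covariant derivative is $O(\rho F^*)$ and its second is $O(F^*)$.

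In particular its trace is uniformly Lipschitz. By the monodromy condition, the trace is close to $2\cos\pi\nu\neq\pm2$ on a tube of fixed radius $r_1$. This defines $\sigma$, and
$$|\nabla\sigma|+\rho|\nabla^2\sigma|\le C\rho F^*\le C.\tag{2.7}$$
The holonomy of $A^\sigma$ on $\sigma^\perp$ is a rotation through $-2\pi\nu+O(\rho)$. Fourier series give (2.3) if $r_1$ is small.

**Lemma 2.8.** *Let $\eta(x)=\|F\|_{L^2(B_2(x))}$. For some $\alpha\in(0,\frac12)$, we have $|\nabla^jF|\le C_j\eta\rho^{\alpha-1-j}$ and $|[\sigma,\Phi]|\le C\eta\rho^\alpha$.*

*Proof.* By (2.6) it suffices to work in balls $B_r$, $r\le r_1$, about a point of $\Gamma$. We may replace $\eta$ by $\|F\|_{L^2(B_1)}$. Then (2.6) gives $F^*\le C\eta\rho^{-3/2}$ and $\|F^*\|_{L^2(B_{r_1})}\le C\eta$.

Put $X=[\sigma,\Phi]$. By (2.7) and $\Delta\Phi=0$, each of $df$, $\nabla X$, $\Delta f$ and $\Delta X$ is $O(F^*)$. The Newtonian potential of $\rho^{-3/2}1_{B_r}$ is $O(r^{1/2})$, and its gradient is $O(\rho^{-1/2})$. It follows that $|df|\le C\eta\rho^{-1/2}$ on $B_{r_1/2}$.

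Let $m(r)=\sup_{B_r}|X|$ and $E(r)=r^{-1}\int_{B_{3r/4}}|\nabla X|^2$. The mean value inequality for $\Delta|X|\ge-CF^*$, followed by (2.3), gives
$$m(r/4)^2\le CE(r)+C\eta^2r.$$
Green's formula on $B_r$, applied to $\Delta|X|^2\ge2|\nabla X|^2-CF^*|X|$, gives
$$m(r/4)^2+C^{-1}E(r)\le m(r)^2+C\eta r^{1/2}m(r).$$
The first inequality shows that $m(r_1/4)\le C\eta$. Together they give $m(r/4)\le\lambda m(r)+C\eta r^{1/2}$ with a fixed $\lambda<1$. Iterating, $|X|\le C\eta\rho^\alpha$.

The interior gradient estimate, on balls of radius comparable to $\rho$, now gives $|\nabla X|\le C\eta\rho^{\alpha-1}$. Since $\Phi=f\sigma-[\sigma,X]$, we obtain $|F|=|\nabla\Phi|\le C\eta\rho^{\alpha-1}$. The higher derivatives follow from (2.6). ∎

### 2.3 Far from the core

At $x\in Z$ we have $w(x)\ge\frac34$. In (2.5), the region $|x-y|<r$ contributes $O(r^{2\alpha})$ and the region $|x-y|>R$ contributes $O(1/R)$. So there is energy at least $C^{-1}$ within distance $C$ of $x$. This also gives the covering statement in (1).

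Off $Z$, put $\hat\Phi=\Phi/|\Phi|$ and $q=d_A\hat\Phi$, and let $\Omega=\Omega^{\hat\Phi}=*d|\Phi|-\kappa$. The form $\Omega$ is $O(\rho^{2\alpha-2})$, so it is locally integrable.

We claim that $\Omega$ is closed across $\Gamma\setminus Z$. We must show that $\int_{\rho=r}\zeta\Omega\to0$ for each test function $\zeta$ supported off $Z$. Replacing $\zeta$ by its restriction $\zeta(s)$ to $\Gamma$ costs $O(r^{2\alpha})$. The integral then becomes $\pm\int\zeta'(s)t_r(s)\,ds$, where $t_r(s)$ is the holonomy angle of $A^{\hat\Phi}$ on a meridian. Since $r|q|\to0$ and $[\sigma,\hat\Phi]\to0$, this angle tends locally uniformly to the locally constant function $2\pi\nu\operatorname{sign}f$. This proves the claim.

Off $Z$ we have $\Delta|\Phi|=|\Phi||q|^2$. So the claim and (1.6) give
$$\int\zeta|q|^2\le\int|d\zeta||q|^2$$
for Lipschitz $\zeta\ge0$ with compact support off $Z$. If $Z$ were empty, letting $\zeta\to1$ would give $q=0$. Then $|\Phi|$ would be constant and $k=0$. This completes (1).

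Now take $\zeta=e^{\min(r_Z,T)/2}$, cut off near $Z$ and near infinity, and let $T\to\infty$. We get
$$\int_{r_Z>1}e^{r_Z/2}|q|^2\le C .$$

The function $v=1-|\Phi|\le1$ is the Newtonian potential of the positive measure $\mu=\Delta|\Phi|$. Since $w/v\to2$ at infinity, comparing spherical means with (2.5) shows that $\mu$ has mass $4\pi k$. We have just shown that $\mu\{r_Z>t\}\le Ce^{-t/2}$.

Given $x$ with $r_Z(x)$ large, write $v=v_1+v_2$, where $v_1$ is the potential of the part $\mu_1$ of $\mu$ within distance $r_Z(x)/2$ of $x$. Then
$$\|dv_1\|^2=\int v_1\,d\mu_1\le Ce^{-r_Z(x)/4},\qquad|dv_2|\le C\omega(x)^2\ \text{ on }B_2(x).$$
Since $|F|^2\le|dv|^2+|q|^2$, we conclude that $\eta\le C\omega^2$. Lemma 2.8, (2.7) and (2.5) now give (2.2). Expanding the kernel of $dv_2$ about the origin gives (3), because $\int|y|\,d\mu(y)\le C_R$.

Finally, the flux of $\Omega$ through large spheres tends to $4\pi k$. If the spheres miss $\Gamma$, the flux lies in $4\pi\mathbb Z$. If $\Gamma$ is a line, remove two small discs around it. The holonomies along their boundaries show that the flux lies in $2\pi\nu(\varepsilon_--\varepsilon_+)+4\pi\mathbb Z$. This proves (4), and Proposition 2.1. ∎

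### 2.4 Limits of sequences

Let $\Psi_i$ be monopoles of charge $k$ with knots $\Gamma_i=M_iK$. After passing to a subsequence, there are points $x_i^1,\dots,x_i^n\in Z_i$ whose mutual distances tend to infinity, such that $Z_i$ stays within bounded distance of them.

Translate $x_i^j$ to the origin. Along a further subsequence, $\Gamma_i$ converges locally smoothly to some $\Gamma^j$. By (2.2), $\Psi_i$ subconverges modulo gauge to a monopole $\Psi^j$ on $\mathbb R^3\setminus\Gamma^j$, and $|\Phi_i|$ and $f_i$ converge locally uniformly.

We call the $\Psi^j$ the *clusters*. Their charges are positive and add up to $k$, since (2.2) prevents any loss of energy at the knot or far from the core. In particular, for fixed $M$, the monopoles with core in a fixed ball form a precompact set.

**Lemma 2.9.** *Suppose $k=1$ and $M_i\to\infty$. Then one of the following holds.*

*(i) There is one cluster. Either $\Gamma^1=\emptyset$, or $\Gamma^1$ is a line and $\varepsilon_+=\varepsilon_-$.*

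*(ii) There are two clusters, both on lines, with charges $\nu$ and $1-\nu$. The sign of $f_i$ goes from $+$ to $-$ across the first, and from $-$ to $+$ across the second.*

*Proof.* Each $\Gamma^j$ is a line or is empty. The sign of $f_i$ is constant between clusters and $\Gamma_i$ is closed, so there are as many clusters with a change from $+$ to $-$ as with the opposite change. By Proposition 2.1(4), these have charges at least $\nu$ and $1-\nu$ respectively. Every other cluster has charge at least $1$. ∎

## 3. The linear theory

### 3.1 The spaces $\mathbb H$ and $\mathbb L$

Let $\mathbb H$ be the space of pairs $\psi=(a,\phi)$ in $H^1_A$. Let $\mathbb L$ be the space of $su(2)$-valued $1$-forms $y$ with
$$\|y\|_{\mathbb L}^2=\|y\|^2+\|\langle\Phi,y\rangle\|^2_{\dot H^{-1}(\mathbb R^3)}<\infty .$$
The map $Q:\mathbb H\times\mathbb H\to L^2\cap L^{6/5}\subset\mathbb L$ is bounded. Also
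$$\langle\Phi,L\psi\rangle=*d\langle\Phi,a\rangle-d\langle\Phi,\phi\rangle+O(|\nabla\Phi||\psi|),$$
so $L:\mathbb H\to\mathbb L$ is bounded, by (2.2) and (2.4). We will also use the larger space
$$\mathbb W=\{(a,\phi):\ a,\,d_Aa\in L^2,\ \phi\in H^1_A\}.$$

This section is devoted to the following statement.

**Proposition 3.1.** *For each $k$ and all large $M$, the operator $L:\mathbb H\to\mathbb L$ of every monopole of charge $k$ has a right inverse of norm at most $C$.*

Subsections 3.2 and 3.3 use only $|\Phi|\le1$ and (2.2)–(2.4). They do not use the equation $V(\Psi)=0$.

### 3.2 One-forms near the knot

**Lemma 3.2.** *Let $b$ be an $su(2)$-valued $1$-form on $\mathbb R^3\setminus\Gamma$ with $b,d_Ab\in L^2$.*

*(a) We can write $b=\tilde b+d_A\xi$ with $\|\tilde b\|_{H^1_A}+\|\xi\|_{H^1_A}\le C(\|b\|+\|d_Ab\|)$. Consequently $b$ is a limit of forms in $C_c^\infty(\mathbb R^3\setminus\Gamma)$ in the norm $\|b\|+\|d_Ab\|$.*

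*(b) If also $d_A^*b\in L^2$, then $\langle\sigma,b\rangle$ is in $H^1$ on a tube around $\Gamma$. Moreover, for a fixed $\delta>0$,*
$$\|\rho^{-\delta}b\|\le C(\|b\|+\|d_Ab\|+\|d_A^*b\|).$$

*(c) If in addition $\Gamma$ is the $x_3$-axis, then the component $b_3$ lies in $H^1_A$.*

*Proof.* (a) Let $\chi_N(\rho)$ be a cut-off function supported in the tube and equal to $1$ near $\Gamma$. Write $\chi_Nb=\beta\sigma+b^\perp$.

The real form $\beta$ has $\beta,d\beta\in L^2(\mathbb R^3)$. By Fourier transform, $\beta=\beta_1+d\zeta$ with $\beta_1,\zeta\in H^1$. If $\chi$ is a slightly larger cut-off function, then
$$\beta\sigma=\big(\chi\sigma\beta_1-\zeta\,d_A(\chi\sigma)\big)+d_A(\chi\zeta\sigma).$$
This has the required form, by (2.2) and (2.4).

Next define $\xi_1\perp\sigma$ by $\nabla^\sigma_\theta\xi_1=b^\perp(\partial_\theta)$. By (2.3), $\|\xi_1/\rho\|\le C\|b^\perp\|$. The form $b'=b^\perp-d_{A^\sigma}\xi_1$ vanishes on $\partial_\theta$. So for $Y=\partial_s$ or $\partial_\rho$,
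$$\nabla^\sigma_\theta\,b'(Y)=\big(d_{A^\sigma}b^\perp-\Omega^\sigma[\sigma,\xi_1]\big)(\partial_\theta,Y).$$
Using (2.3) again, $\|b'/\rho\|\le C(\|b\|+\|d_Ab\|)$. Hence $\xi_1\in H^1_A$. The remaining form
$$b''=b^\perp-d_A\xi_1+(1-\chi_N)b$$
has $b''/\rho$ and $d_Ab''$ in $L^2$, with the same bound.

Choose $\xi_2$ to minimize $\|(b''-d_A\xi_2)/\rho\|^2+\|\xi_2/\rho^2\|^2$, and put $b'''=b''-d_A\xi_2$. The Euler–Lagrange equation is $d_A^*(\rho^{-2}b''')=\rho^{-4}\xi_2$. So $b'''/\rho$, $d_Ab'''$ and $d_A^*b'''$ are all bounded in $L^2$. The Bochner formula, with cut-off functions whose gradients are $O(1/\rho)$, bounds $\nabla b'''$.

The density statement follows from density in $H^1_A$, since $\|[F,\xi]\|\le C\|\xi\|_{H^1_A}$.

(b) Now $d^*\beta\in L^2$, so $\beta\in H^1$ and (2.4) applies to it. Also $d_A^*b^\perp\in L^2$. For $t>0$ and $\delta\leq\frac12$ put $g=(\rho+t)^{-\delta}$. Then
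$$\|gb^\perp\|^2=\langle b^\perp,g^2(b^\perp-d_A\xi_1)\rangle+\langle d_A^*b^\perp,g^2\xi_1\rangle-\langle b^\perp,d(g^2)\xi_1\rangle .$$
The first two terms are controlled because $g^2\le1/\rho$. The last is at most $C\delta\|gb^\perp\|^2$, since (2.3) holds circle by circle. Choose $\delta$ small and let $t\to0$.

(c) By a partition of unity, we may assume that $b$ is supported in a small ball about a point of $\Gamma$. The form $\Omega^\sigma=O(\rho^{\alpha-1})$ is closed across $\Gamma$. Its Biot–Savart integral, corrected by a smooth form, is a bounded primitive. So in some gauge $A$ differs by a bounded form from a flat connection $A_0$ that is invariant under $x_3$-translation.

Mollify $b$ in $x_3$. Cartan's formula $d_{A_0}b_3=\partial_3b-\iota_{\partial_3}d_{A_0}b$ shows that the mollified $b_3$ lies in $H^1_{A_0}$. Pairing this formula with $d_{A_0}b_3$ and integrating by parts gives
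$$\|d_{A_0}b_3\|\le\|d_{A_0}^*b\|+\|d_{A_0}b\|.$$
Now remove the mollification. ∎

**Corollary 3.3.** *For every $\psi=(a,\phi)\in\mathbb W$ there is a $\xi\in H^1_A$ such that*
$$\|d_Aa\|+\|\nabla\phi\|+\|\xi\|_{H^1_A}+\|\psi-D\xi\|_{\mathbb H}\le C(\|L\psi\|+\|\psi\|).$$

*Proof.* We have $|\langle*d_Aa,d_A\phi\rangle|=|\langle a,*[F,\phi]\rangle|\le C\|a\|\|\nabla\phi\|$. Expanding $\|*d_Aa-d_A\phi\|^2$ therefore bounds the first two terms. Apply Lemma 3.2(a) to $a$, and note that $[\Phi,\xi]\in H^1_A$ by (2.4). ∎

### 3.3 An estimate for the adjoint

Put $n(b)=\|[\Phi,b]\|+\|\omega b\|$. We will use the identity
$$b=\langle\Phi,b\rangle\Phi-[\Phi,[\Phi,b]]+wb,\qquad w\le C\omega.\tag{3.4}$$
Cut-off functions at infinity are taken to be functions of $r_Z/R$, so their gradients are $O(\omega)$.

**Lemma 3.5.** *Suppose $n(b)<\infty$ and $d_Ab\in L^2$. Then for either sign,*
$$\|[\Phi,b]\|\le C\big(\|*d_Ab\pm[\Phi,b]\|+\|\omega^{3/2}b\|\big).$$
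*Moreover $n(b)\le C(\|L^*b\|+\|\omega^{3/2}b\|)$.*

*Proof.* Cover $\Gamma$ by balls of radius $r_1/2$ with centers $x_j\in\Gamma$ and bounded overlap. Patch the sections $f(x_j)\sigma$ on these balls with $\Phi$ away from $\Gamma$. By (2.2), this gives a section $\Phi'$ with $|\Phi'-\Phi|+|\nabla\Phi'|\le C\omega^2$.

By (3.4), $|[b\wedge b]|\le C|b|(|[\Phi,b]|+\omega|b|)$. Apply Stokes' theorem to $\langle\Phi',[b\wedge b]\rangle$. This is allowed near $\Gamma$ by Lemma 3.2(a), and at infinity because $\omega|[b\wedge b]|\in L^1$. We get
$$|\langle*d_Ab,[\Phi',b]\rangle|\le C\int\omega^2|b|\big(|[\Phi,b]|+\omega|b|\big).$$
Pairing $*d_Ab\pm[\Phi,b]$ with $[\Phi',b]$ now gives the first inequality.

Let $\beta=\langle\Phi,b\rangle$. Off $\Gamma$,
$$|d\beta|+|d^*\beta|\le C(|L^*b|+\omega^2\rho^{\alpha-1}|b|).$$
By (2.4), $\omega^2\beta$ has norm at most $C\|\omega\beta\|$ in $L^2\cap\dot H^{-1}$. So by Fourier transform we can solve $*dy-du=\omega^2\beta$ with $\|(y,u)\|_{H^1}\le C\|\omega\beta\|$. Pair this equation with $\beta$, integrate by parts and use (2.4). The result is
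$$\|\omega\beta\|\le C(\|L^*b\|+\|\omega^2b\|).$$
The second inequality follows from this, the first inequality and (3.4). ∎

### 3.4 The model case has zero cokernel

**Lemma 3.6.** *Let $\Psi$ be a monopole of positive charge, with $\Gamma$ a line or empty. If $n(b)<\infty$ and $L^*b=0$, then $b=0$.*

*Proof.* Off $\Gamma$ the form $b$ is smooth. Apply $*d_A$ to $*d_Ab=[\Phi,b]$ and use $d_A^*b=0$. The curvature terms cancel by the Bogomolny equation, leaving
$$\nabla^*\nabla b_j-[\Phi,[\Phi,b_j]]=0,\qquad j=1,2,3.$$
If $b_j$ is locally in $H^1_A$, we may test against $\chi^2b_j$, with $\chi$ a cut-off function at infinity. As $\omega b\in L^2$, this gives $\nabla b_j=0$. Then $b_j=0$, since $\omega\notin L^2$. This settles the case $\Gamma=\emptyset$.

If $\Gamma$ is the $x_3$-axis, the same argument and Lemma 3.2(c) give $b_3=0$. The remaining equations say that $u=b_1-ib_2$ satisfies
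$$(\nabla_1+i\nabla_2)u=0,\qquad\nabla_3u=i[\Phi,u].$$
So the complex bilinear square $p=\langle u,u\rangle$ is independent of $x_3$ and holomorphic in $z=x_1+ix_2\ne0$. The condition $\omega b\in L^2$ gives $\int_{\mathbb C}|p|(1+|z|)^{-1}<\infty$. This forces every Laurent coefficient of $p$ to vanish.

Thus $b_1$ and $b_2$ are orthogonal and of equal length, so $|[\Phi,b]|^2\ge\frac12|\Phi|^2|b|^2$. On vertical lines with $|z|$ large we therefore have
$$\partial_3\langle\Phi,[b_1,b_2]\rangle=-|[\Phi,b]|^2+O(|F||b|^2)\le-C^{-1}|b|^2 .$$
On almost every such line $b$ is square integrable, so it vanishes there. Unique continuation gives $b=0$. ∎

### 3.5 Proof of Proposition 3.1

**Step 1.** For large $M$, every $b$ with $n(b)<\infty$ satisfies
$$n(b)\le C\|L^*b\|.\tag{3.7}$$
Otherwise there are $M_i\to\infty$, monopoles $\Psi_i$ and forms $b_i$ with $n(b_i)=1$ and $\|L^*b_i\|\to0$. By Lemma 3.5, the $L^2$ norm of $b_i$ on a fixed ball about one of the clusters is bounded below. By Rellich's theorem and Lemma 3.2(b), $b_i$ subconverges in $L^2$ on every ball about that cluster. The limit contradicts Lemma 3.6.

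**Step 2.** Let $\|y\|_{\mathbb L}=1$. Solve $*d\beta-du=\langle\Phi,y\rangle$ with $\|(\beta,u)\|_{H^1}\le C$, and put $\psi_1=(\beta\Phi,u\Phi)\in\mathbb H$. By (3.4) and (2.4),
$$y-L\psi_1=[\Phi,y_1]+\omega y_2,\qquad\|y_1\|+\|y_2\|\le C.$$
Forms of this shape, with the quotient norm, make up a Hilbert space that embeds boundedly in $\mathbb L$. Its dual norm is equivalent to $n$.

By (3.7) and the Hahn–Banach theorem, there is a $\psi_2\in C_c^\infty(\mathbb R^3\setminus\Gamma)$ with
$$\|\psi_2\|\le C,\qquad\|y-L\psi_1-L\psi_2\|_{\mathbb L}\le\tfrac14.$$
Corollary 3.3 gives $\xi$ with $\|\psi_2-D\xi\|_{\mathbb H}\le C$. Since $LD\xi=0$, the element $\psi=\psi_1+\psi_2-D\xi$ satisfies $\|\psi\|_{\mathbb H}\le C$ and $\|y-L\psi\|_{\mathbb L}\le\frac14$. Iteration gives an exact solution of bounded norm. The solution of least norm depends linearly on $y$. ∎

**Corollary 3.8.** *Let $M_i\to\infty$, let $\Psi^1$ be a cluster of the sequence $\Psi_i$, and let $\psi\in\mathbb H$ be in the kernel of its linearization. Then there are $\psi_i\in\ker L_{\Psi_i}$, bounded in $\mathbb H$, that converge in $L^2_{loc}$ to $\psi$ at this cluster and to $0$ at the others.*

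*Proof.* Approximate $\psi$ within $\epsilon$ by a form in $C_c^\infty(\mathbb R^3\setminus\Gamma^1)$. For large $i$, the operator $L_{\Psi_i}$ sends this form to an element of norm at most $C\epsilon$. Correct it by Proposition 3.1, and let $\epsilon\to0$ slowly as $i\to\infty$. ∎

## 4. The moduli space as a manifold

In this section $\Gamma=MK$ is fixed, and constants may depend on it.

### 4.1 Comparing two solutions

**Lemma 4.1.** *Let $\Psi_i,\Psi_i'$ be monopoles of charge $k$ whose cores stay within bounded distance of points $x_i$. Suppose that after translation by $-x_i$ the two sequences have the same limit. Assume either that (a) $x_i=0$, or that (b) $|x_i|\to\infty$ and $f_i,f_i'$ have the same sign $\varepsilon$ on $\Gamma$. Then there are gauge transformations $g_i$ with $\|g_i\Psi_i'-\Psi_i\|_{\mathbb H}\to0$, the norm being taken at $\Psi_i$.*

*Proof.* We omit the index $i$ and fix a large $T$. Let $E_T=\{|x|\le T,\ \rho\ge1/T\}$ in case (a), and $E_T=B_T(x_i)$ in case (b). Let $O$ be the complement of $E_T\cup\Gamma$.

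**Step 1.** Define a unit section $e$ on $O$. In case (a) it is $\sigma$ near $\Gamma$ and $\hat\Phi$ near infinity. In case (b) it is the normalization of $\chi_N\varepsilon\sigma+(1-\chi_N)\hat\Phi$. Define $e'$ from $\Psi'$ in the same way.

By (2.2), the off-diagonal part $t=(A-A^e,\ \Phi-\langle e,\Phi\rangle e)$ is uniformly bounded, and $\limsup_i\|t\|_{H^1_A(O)}\to0$ as $T\to\infty$. The same holds for $t'$. Local convergence, (2.2) and Proposition 2.1(3) give, as $i\to\infty$,
$$\Omega^{e'}-\Omega^e\to0,\qquad d\big(\langle e',\Phi'\rangle-\langle e,\Phi\rangle\big)\to0\qquad\text{in }L^2\cap L^{6/5}(O).$$
By the Sobolev inequality, $\langle e',\Phi'\rangle-\langle e,\Phi\rangle\to0$ in $H^1(O)$.

**Step 2.** Choose a gauge in which $\Psi'-\Psi\to0$ smoothly on $E_{2T}$, and $e'=e$ on the collar $E_{2T}\setminus E_T$. This gauge extends over $O$ with $e'=e$. In case (a), this is because $O$ deformation retracts to the collar. In case (b), the only obstruction is the difference of the degrees of the two eigenline bundles on a torus around $\Gamma$. Both degrees vanish, since the flux through $\{\rho=r\}$ is $O(r^\alpha)$.

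**Step 3.** Write $A'^{e}-A^e=\beta e$ on $O$. Let $\chi$ vanish near $E_T$ and equal $1$ outside $E_{2T}$. The closed form $d(\chi\beta)$ tends to $0$ in $L^2\cap L^{6/5}$. Its Biot–Savart primitive $\beta_0$ therefore tends to $0$ in $H^1(\mathbb R^3)$. It is also bounded near $\Gamma$.

The two limit holonomies agree, so the meridian period of $\chi\beta-\beta_0$ lies in $4\pi\mathbb Z$. Hence $\chi\beta-\beta_0=d\zeta$ for some $\zeta:\mathbb R^3\setminus\Gamma\to\mathbb R/4\pi\mathbb Z$. On the connected set $E_{2T}$ we have $d\zeta\to0$ in $H^1$. After subtracting a constant, $\zeta$ has a real lift there that tends to $0$ in $H^2$.

Apply $\exp(\chi\zeta e)$ to $\Psi'$. Outside $E_{2T}$ this replaces $\beta$ by $\beta_0$. The norm of $t'$ is gauge invariant. Measuring it with $A$ instead of $A'$ costs at most $C\|A'-A\|$, which is small. So $\limsup_i\|\Psi'-\Psi\|_{\mathbb H}\to0$ as $T\to\infty$, and a diagonal argument finishes the proof. ∎

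### 4.2 Proof of Theorem 1.4

Fix $\Psi\in\mathcal M_k$ and let $\mathfrak g=\{\xi:D\xi\in\mathbb H\}$. The operator $D$ has no kernel, since otherwise $\Phi$ would be a bounded harmonic function times a parallel section, and $k$ would be $0$. So $D$ has no kernel on some compact connected domain in $\mathbb R^3\setminus\Gamma$, and there $\|\xi\|\le C\|D\xi\|$. The oscillation of $|\xi|$ on $\mathbb R^3$ is bounded by $C\|\nabla\xi\|_{L^2\cap L^6}$. Hence
$$\|\xi\|_{L^\infty}\le C_\Psi\|D\xi\|_{L^2\cap L^6}.\tag{4.2}$$
Thus $\mathfrak g$ is a Hilbert space with norm $\|D\xi\|_{\mathbb H}$, and its elements act boundedly on $\mathbb H$ by the bracket. The exponential series shows that the gauge action is smooth, with
$$e^\xi(\Psi+\psi)-\Psi=\psi-D\xi+O\big(\|\xi\|_{\mathfrak g}^2+\|\xi\|_{\mathfrak g}\|\psi\|_{\mathbb H}\big).\tag{4.3}$$
By the inverse function theorem, this is a local diffeomorphism $\mathfrak g\times(D\mathfrak g)^\perp\to\mathbb H$.

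If $g(\Psi+\psi_1)=\Psi+\psi_2$ with $\psi_1,\psi_2$ small, then $Dg=g\psi_1-\psi_2g$. Applying (4.2) to the $su(2)$-part of $g$ gives $g=\pm e^\xi$ with $\xi$ small in $\mathfrak g$. So $(D\mathfrak g)^\perp$ is a slice. By Proposition 3.1, the small solutions in the slice form a manifold, with tangent space $\ker L/D\mathfrak g$ at $0$.

Each such solution $\Psi+\psi$ is a monopole in the sense of Definition 1.1. It has finite energy and is smooth in some gauge. Its mass is $1$, by interior regularity and $|\Phi+\phi|-1\in L^6$. The trace of its meridian holonomy is Lipschitz, since that part of subsection 2.2 did not use the monodromy condition. The meridian holonomies of $A$ and $A+a$ differ by at most $C\oint|a|$, and
$$\text{the mean of }\oint|a|\text{ over }\{\rho<r\}\text{ is at most }C\|a\|_{L^2(\rho<r)}.\tag{4.4}$$
So the monodromy is $\gamma$. The charge is an integer close to $k$, and so equals $k$.

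We thus have a continuous injection of this manifold into $\mathcal M_k$. By Proposition 2.1(1), all monopoles in some neighbourhood of $\Psi$ in $\mathcal M_k$ have their cores in a fixed ball. So $\mathcal M_k$ is locally compact, and Lemma 4.1(a) shows that the injection is open. In particular the manifold is finite dimensional.

The transition maps are compositions of bounded affine maps and projections to slices, so they are smooth. The quotient is Hausdorff, because gauge transformations between convergent sequences subconverge. ∎

## 5. Monopoles far from the knot

From now on $k=1$ and $M$ is large.

### 5.1 The center map

Arguing by contradiction with Lemma 2.9, every $\Psi\in\mathcal M_1$ satisfies the following.

- If $Z\cap\Gamma=\emptyset$, then $\operatorname{diam}Z\le C$.
- If $Z\cap\Gamma\neq\emptyset$, then all of $Z$ is within distance $C$ of $\Gamma$.

Fix a smooth radial function $\tau\ge0$ on $su(2)$ that equals $1$ for $|\cdot|\le\frac12$ and $0$ for $|\cdot|\ge\frac34$. The *center* of $\Psi$ is
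$$c(\Psi)=\int x\,\tau(\Phi)\,dx\Big/\int\tau(\Phi)\,dx .$$
When $Z$ has bounded diameter, the integrals can be taken over a ball of bounded radius. Then $c$ is a $C^2$ function of $\psi\in\mathbb H$ near $0$, with uniform bounds. The derivative $dc(\psi)$ depends only on $\langle\Phi,\phi\rangle$. It equals $-v(c)$ if $\phi=\nabla_v\Phi$ for a Killing field $v$.

For $\varepsilon=\pm$ and $R$ large, define the closed set
$$\mathcal B_\varepsilon=\{\Psi\in\mathcal M_1:\ \varepsilon f>\tfrac12\text{ on }\Gamma,\ \operatorname{dist}(c(\Psi),\Gamma)\ge R\}.$$

**Proposition 5.1.** *If $R$ is large, and $M$ is large in terms of $R$, then*
$$c:\mathcal B_\varepsilon\to\{x:\operatorname{dist}(x,\Gamma)\ge R\}$$
*is a $C^2$ diffeomorphism.*

### 5.2 The derivative of the center map

**Lemma 5.2.** *Let $R$ and $M$ be large and $\Psi\in\mathcal B_\varepsilon$. For every $\psi\in\mathbb H$ there is a $\xi\in\mathfrak g$ with*
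$$\|\psi-D\xi\|_{\mathbb H}\le C(\|L\psi\|_{\mathbb L}+|dc(\psi)|).$$

*Proof.* By Proposition 3.1 we may assume $L\psi=0$. The elements $D\xi$ that lie in $L^2$ form a closed subspace, by the local inequality preceding (4.2). This subspace contains $D\Phi$. It lies in $\mathbb W$, because $|\xi|$ is a constant plus a function in $\dot H^1$, so that $|F||\xi|\in L^2$.

Replace $\psi$ by its projection orthogonal to this subspace. Then $\psi\in\mathbb W$, $L\psi=0$, $D^*\psi=0$ and $\psi\perp D\Phi$. By Corollary 3.3, it suffices to prove that $\|\psi\|\le C|dc(\psi)|$.

The equations imply
$$\nabla^*\nabla\phi-[\Phi,[\Phi,\phi]]=-2\sum_j[\nabla_j\Phi,a_j].$$
Testing against $\phi$ and using (2.4) gives $\|\nabla\phi\|+\|[\Phi,\phi]\|\le C\|\omega\psi\|$. Lemma 3.5 then gives $\|[\Phi,a]\|\le C\|\omega\psi\|$.

The pair $(\beta,u)=\langle\Phi,\psi\rangle$ satisfies $|*d\beta-du|+|d^*\beta|\le C|F||\psi|$. The right side has $\dot H^{-1}$ norm at most $C\|\omega\psi\|$, so $\|(\beta,u)\|\le C\|\omega\psi\|$. By (3.4),
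$$\|\psi\|\le C\|\omega\psi\|.$$

Suppose the lemma fails along a sequence with $R_i,M_i\to\infty$, $\|\psi_i\|=1$ and $dc(\psi_i)\to0$. The only cluster is the standard monopole. By the last inequality, $\psi_i$ subconverges locally to a nonzero element of its $L^2$ kernel. This element is orthogonal to $D\Phi$, since $D\Phi_i$ converges strongly by (2.2). It is also killed by $dc$. This contradicts the description of the kernel in subsection 1.3. ∎

### 5.3 Proof of Proposition 5.1

By Lemma 5.2, $dc$ is injective on tangent spaces. It is surjective for large $R$ and $M$, by Corollary 3.8 applied to the translations of the standard monopole. By subsection 2.4 the map $c$ is proper. So it is a covering, possibly empty, of a connected manifold. We fix $M$ and count its sheets near infinity.

**There is at most one sheet.** Suppose $\Psi_i\ne\Psi_i'$ in $\mathcal B_\varepsilon$ have the same center, which tends to infinity. By Lemma 4.1(b), the numbers $\delta_i=\inf_g\|g\Psi_i'-\Psi_i\|_{\mathbb H}>0$ tend to $0$. Choose a difference $\psi_i$ of norm at most $2\delta_i$.

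Both $L\psi_i$ and $dc(\psi_i)$ are $O(\delta_i^2)$. By Lemma 5.2, $\psi_i=D\xi_i+O(\delta_i^2)$. The constant in (4.2) is uniform here, because $\Psi_i$ converges to the standard monopole near its center. So (4.3) gives
$$\|e^{\xi_i}(\Psi_i+\psi_i)-\Psi_i\|_{\mathbb H}=O(\delta_i^2),$$
which contradicts the definition of $\delta_i$.

**There is at least one sheet.** Let $\varpi$ be a closed $1$-form on $\mathbb R^3\setminus\Gamma$ with bounded support, equal to $d\theta$ on the tube. Let $\chi\in C_c^\infty(\mathbb R^3)$ equal $1$ on its support. Let $(A_0,\Phi)$ be the standard monopole centered at a distant point $x$. Put
$$\Psi_x=\big(A_0-\chi[\hat\Phi,d_{A_0}\hat\Phi]+\varepsilon\nu\varpi\hat\Phi,\ \Phi\big).$$
This configuration has monodromy $\gamma$, with $\sigma=\varepsilon\hat\Phi$. It satisfies (2.2)–(2.4) with constants independent of $x$. The error $V(\Psi_x)$ is supported in $\operatorname{supp}\chi$ and tends uniformly to $0$ as $|x|\to\infty$.

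The proof of Proposition 3.1 applies to $\Psi_x$ for large $|x|$. In Step 1 the limit is the standard monopole. In Step 2 the extra term $LD\xi=[V(\Psi_x),\xi]$ is small. The contraction principle therefore gives solutions $\Psi_x+\psi_x$ with $\|\psi_x\|_{\mathbb H}\to0$.

As in subsection 4.2, these are monopoles of charge one. Their cores stay within bounded distance of $x$, by Proposition 2.1(1). By (4.4), their functions $f$ are close to $\varepsilon$ in the mean on the tube. So they lie in $\mathcal B_\varepsilon$. ∎

## 6. Monopoles close to the knot

Fix $R$ so that Proposition 5.1 holds for both $R-1$ and $R$. Let $\mathcal N$ be the complement in $\mathcal M_1$ of the interior of $\mathcal B_+\cup\mathcal B_-$. The cores of its points lie within bounded distance of $\Gamma$. So $\mathcal N$ is a compact manifold, and its boundary consists of the two tori $\partial\mathcal B_\pm$.

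**Proposition 6.1.** *For large $M$, the manifold $\mathcal N$ is homeomorphic to $T^2\times[0,1]$.*

We will prove this using the function
$$h(\Psi)=\int_\Gamma f\,ds .$$

### 6.1 The derivative of $h$

For $x\in\Gamma$, let $\operatorname{tr}\phi(x)$ be the limit, as $r\to0$, of the mean of $\langle\sigma,\phi\rangle$ over $B_r(x)$. The limit is taken in $L^1_{loc}(\Gamma)$.

Call a function *negligible* if it is $O(\rho^\alpha|u|)$ for some $u\in H^1_{loc}$. By (2.4) with $\delta<\alpha$, the means of a negligible function tend to $0$. In particular, $\operatorname{tr}\phi$ does not change when we add $D\xi$ to $\psi$, for $\xi\in H^1_A$.

**Lemma 6.2.** *(a) If $\psi\in\mathbb H$ and $L\psi=0$, then $\operatorname{tr}\phi$ exists and is integrable on $\Gamma$. Put $T(\psi)=\int_\Gamma\operatorname{tr}\phi$.*

*(b) The function $h$ is smooth on $\mathcal M_1$, and $dh=T$.*

*(c) In the situation of Corollary 3.8, $T(\psi_i)\to T(\psi)$.*

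*Proof.* Let $e$ be either $\Phi$ or $\chi\sigma$, where $\chi$ is a smooth function with compact support in $\{\rho<r_1\}$. For $\psi\in\mathbb H$ put $u=\langle e,\phi\rangle$. Then
$$S:=du-*d\langle e,a\rangle=\langle d_Ae,\phi\rangle-*\langle d_Ae\wedge a\rangle+\langle e,[\Phi,a]-L\psi\rangle .$$
We have $\Delta u=\operatorname{div}S$ on $\mathbb R^3$. In each case below $S\in L^1\cap L^2$, so
$$u(x)=\int\frac{\langle S(y),x-y\rangle}{4\pi|x-y|^3}\,dy.\tag{6.3}$$
By Newton's theorem, averaging this kernel over a ball centered at $x$ does not increase its norm. Suppose $|S|/\rho\in L^1$. Then (1.5) and dominated convergence show that the means of $u$ converge in $L^1(\Gamma)$ to the right side of (6.3).

(a) For $e=\chi\sigma$ we have $|S|\le C|\psi|$, with compact support. So $\operatorname{tr}\phi$ exists.

For $e=\Phi$ we have $|S|\le C\omega^2\rho^{\alpha-1}|\psi|$, and the means of $u$ converge to $f\operatorname{tr}\phi$. For $t\geq1$, split the integral (6.3) at $r_Z(y)=t/2$. Since $|f|\ge\frac12$ on $\Gamma\setminus Z$, (1.5) and (2.4) give
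$$\int_{\Gamma\cap\{r_Z>t\}}|\operatorname{tr}\phi|\le\frac Ct\|S\|_{L^1}+C\|\omega^2\rho^{\frac\alpha2-1}\|_{L^2(r_Z>t/2)}\|\rho^{\frac\alpha2-1}\psi\|\le Ct^{-1/2}\|\psi\|_{\mathbb H}.\tag{6.4}$$

(b) Let $\Psi+\psi$ be a nearby solution. By (4.4), its axis and that of $\Psi$ agree in the mean as $\rho\to0$. So its function $f$ differs from that of $\Psi$ on $\Gamma$ by $\operatorname{tr}\phi$.

Use (6.3) with $e=\chi_N\sigma$ and $L\psi=-Q(\psi,\psi)$. Since $\int|\psi|^2/\rho\le C\|\psi\|^2_{\mathbb H}$, this expresses $h(\Psi+\psi)-h(\Psi)$ as the restriction of a continuous quadratic polynomial on $\mathbb H$. Its linear part is $T$ on $\ker L$.

(c) By (6.4), it suffices to treat a bounded neighbourhood of each cluster. Use (6.3) with $e=\chi\sigma_i$. The sources $S_i$ have bounded support, are bounded in $L^6$, and converge in $L^2_{loc}$ off the limit curve. So they converge in $L^3$. By (1.5), the integrals of the kernel over $\Gamma_i$ converge in $L^{3/2}_{loc}$ as functions of $y$. ∎

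### 6.2 The model case

**Lemma 6.5.** *Let $\Gamma$ be the $x_3$-axis, and let $\Psi$ be a monopole of charge $k>0$. There are $\psi_1,\psi_2,\psi_3\in\mathbb H\cap\ker L$ with*
$$T(\psi_1)=\varepsilon_+-\varepsilon_-,\qquad T(\psi_2)=0,\qquad T(\psi_3)=k(\varepsilon_++\varepsilon_-).$$
*Moreover $dc(\psi_1)=-\partial_3$ and $dc(\psi_2)=-\partial_\theta$. In particular $T$ is never zero on the whole kernel.*

*Proof.* By Corollary 3.3 it suffices to find these elements in $\mathbb W$. For any Killing field $v$, the pair $(\iota_vF,\nabla_v\Phi)$ solves $L\psi=0$ off $\Gamma$.

**Translation.** Let $\psi_1=(\iota_{\partial_3}F,\nabla_3\Phi)$. It lies in $\mathbb W$, by Lemma 3.2(c) applied to $b=d_A\Phi$. The function $\langle\sigma,\nabla_3\Phi\rangle$ differs from $\partial_3f$ by a negligible term. So $T(\psi_1)=\varepsilon_+-\varepsilon_-$.

**Rotation.** Let $v=\partial_\theta$ and $\xi_0=kx_3(1+|x|^2)^{-1/2}\Phi$. With $r=|x|$ we have $\iota_v(*dr/r^2)=d(x_3/r)$. So Proposition 2.1(3) and the exponential decay of $q$ show that
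$$(\iota_vF,\nabla_v\Phi)-D\xi_0\in L^2.$$
This element is locally in $\mathbb W$ by (2.2). It is globally in $\mathbb W$ by Corollary 3.3, applied with cut-off functions. Project it orthogonally to the $L^2$ closure of $D(C_c^\infty)$. We obtain
$$\psi_2=(a,\phi)=(\iota_vF,\nabla_v\Phi)-D\xi\in\mathbb W,\qquad\xi-\xi_0\in L^6,\qquad D^*\psi_2=0 .$$
The function $\langle\sigma,\phi\rangle$ is negligible, so $T(\psi_2)=0$. The formulas for $dc$ follow from subsection 5.1.

**The complex structure.** A direct check shows that the equations $L\psi=0$, $D^*\psi=0$ are preserved by
$$I(a_1,a_2,a_3,\phi)=(-a_2,a_1,\phi,-a_3).$$
This is one of the usual complex structures on the space of monopoles [AH]. Put $\psi_3=I\psi_2$. By Lemma 3.2(c), $a_3\in H^1_A$. Together with $L\psi_3=0$, this gives $\psi_3\in\mathbb W$.

On a tube around $\Gamma$,
$$d\langle\sigma,\xi\rangle=\langle\sigma,\iota_vF\rangle-\langle\sigma,a\rangle+\langle d_A\sigma,\xi\rangle\in L^6,$$
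by (2.2) and Lemma 3.2(b). So $\langle\sigma,\xi\rangle$ is continuous, and its oscillation on unit segments of the tube tends to $0$ at both ends. Since $\xi-\xi_0\in L^6$, it tends to $\pm k\varepsilon_\pm$ as $x_3\to\pm\infty$.

The Higgs component of $\psi_3$ is $\nabla_3\xi-F(v,\partial_3)$. Its $\sigma$-component differs from $\partial_3\langle\sigma,\xi\rangle$ by a negligible term. Hence $T(\psi_3)=k(\varepsilon_++\varepsilon_-)$. ∎

### 6.3 Proof of Proposition 6.1

For large $M$, the function $h$ has no critical point on $\mathcal N$. Indeed, a sequence of critical points with $M_i\to\infty$ would have a cluster on a line. This would contradict Lemma 6.5, Corollary 3.8 and Lemma 6.2.

On $\partial\mathcal N$, consider the covector $p=dh\circ(dc)^{-1}$. We claim that for large $M$ it does not vanish on the normal vector of the torus $\{\operatorname{dist}(\cdot,\Gamma)=R\}$.

Otherwise take a sequence of counterexamples with $M_i\to\infty$. It has a single cluster, centered at distance $R$ from a line, with $\varepsilon_+=\varepsilon_-$. Lift $\psi_1,\psi_2,\psi_3$ by Corollary 3.8. The first two lifts show that $p_i\to0$ on two vectors that converge to a basis of the tangent plane of the limit cylinder. Since $p_i$ vanishes on the normal vector, $p_i\to0$. This contradicts $T(\psi_3)=\pm2$.

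A partition of unity now gives a $C^1$ vector field $X$ on $\mathcal N$ with $dh(X)>0$ that is transverse to the boundary. By compactness, every trajectory enters and leaves through the boundary. There are exactly two boundary components, so $X$ points inward on one and outward on the other. Its flow gives the product structure. ∎

**Remark 6.6.** The function $h$ has opposite signs on the two tori, so it has a zero on $\mathcal N$. As $M\to\infty$, such zeros must fall under case (ii) of Lemma 2.9. So monopoles singular along a line, with charges $2\gamma$ and $1-2\gamma$, do exist.

## 7. The topology of the moduli space

### 7.1 Proof of Theorem 1.2

Let $X_K\subset S^3$ be the knot exterior. By Propositions 5.1 and 6.1, $\mathcal M_1$ consists of two copies of $X_K\setminus\{\infty\}$ glued along their boundaries. Let $\mu_\varepsilon$ and $\lambda_\varepsilon$ be the meridian and the Seifert longitude of $\partial\mathcal B_\varepsilon$. We find the gluing map by constructing two circle-valued functions on $\mathcal N$.

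**The longitudinal holonomy.** Let $\lambda$ be the Seifert longitude of $\Gamma$ at radius $r_1/2$. Let $\vartheta(\Psi)\in\mathbb R/4\pi\mathbb Z$ be the holonomy angle of $A^\sigma$ along $\lambda$. This function is continuous on all of $\mathcal M_1$. It has degree $0$ on $\lambda_\varepsilon$, which bounds in $\mathcal B_\varepsilon$.

On $\mathcal B_\varepsilon$, the section $\sigma$ is close to $\varepsilon\hat\Phi$ along $\lambda$. Interpolating between the two shows that $\vartheta$ is homotopic to $\varepsilon\hat\vartheta$, where $\hat\vartheta$ is the holonomy angle of $A^{\hat\Phi}$.

The flux of $\Omega$ through a Seifert surface of $\lambda$ is a real lift of $\hat\vartheta$, as long as the core misses that surface. Moving the surface to the other side of the core changes this lift by the flux out of the core, which is $4\pi$. When the center goes once around a meridian, this happens exactly once. So $\hat\vartheta$ has degree $\pm1$ on $\mu_\varepsilon$, with a sign independent of $\varepsilon$. Orienting the circle suitably, $\vartheta$ has degree $\varepsilon$ on $\mu_\varepsilon$.

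**The position along the knot.** For $\Psi\in\mathcal N$, choose $s_0(\Psi)\in\Gamma$ as follows. If the set $\{f>\frac12\}\subset\Gamma$ is neither empty nor all of $\Gamma$, take the initial point of a longest component. Otherwise take a point of $\Gamma$ nearest to $Z$. In both cases $s_0$ is within bounded distance of $Z$.

We claim that for large $M$, each $\Psi\in\mathcal N$ has a neighbourhood on which $s_0$ varies by at most $C$. Otherwise we find $M_i\to\infty$ and pairs $\Psi_i,\Psi_i'$ whose points $s_0$ move infinitely far apart, while $f_i'-f_i$ and $|\Phi_i'|-|\Phi_i|$ tend uniformly to $0$. In case (i) of Lemma 2.9, both points stay near the only cluster. In case (ii), both stay near the cluster across which the sign of $f_i$ goes from $-$ to $+$. This is a contradiction.

The length of $\Gamma$ tends to infinity with $M$. So averaging nearby values of $s_0$ with a partition of unity gives a continuous map $s:\mathcal N\to\Gamma$ within bounded distance of $s_0$. On each boundary torus, $s$ is homotopic to the projection of the center to $\Gamma$. It therefore has degree $0$ on $\mu_\varepsilon$ and degree $1$ on $\lambda_\varepsilon$.

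**Conclusion.** The map $(\vartheta,s)$ induces an isomorphism $H_1(\mathcal N)\to\mathbb Z^2$. It sends $\mu_\varepsilon$ to $(\varepsilon,0)$ and $\lambda_\varepsilon$ to $(0,1)$. So the gluing is
$$\mu_+=-\mu_-,\qquad\lambda_+=\lambda_- .$$

For any oriented knots $K_1,K_2$, the exterior of $K_1\#K_2$ is the union of $X_{K_1}$, $X_{K_2}$ and the product of a pair of pants with a meridian. The $0$-surgery caps off the pair of pants to an annulus. Hence $S^3_0(K_1\#K_2)$ is $X_{K_1}\cup X_{K_2}$, glued by $\mu_1=\mu_2$ and $\lambda_1=-\lambda_2$.

Reversing a knot changes the signs of both its meridian and its longitude. So $K_1=K$ and $K_2=K^r$ give exactly our gluing. Homeomorphic $3$-manifolds are diffeomorphic, and the theorem follows. ∎

### 7.2 Proof of Corollary 1.3

We use two results from $3$-manifold topology.

- Knots whose exteriors are orientation-preservingly homeomorphic are isotopic as unoriented knots [GL].
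- The JSJ graph of a nontrivial knot exterior is a tree, rooted at the piece containing the boundary. For a composite knot, this piece is a planar surface times a meridian, and its complement consists of the exteriors of the prime summands. For a prime knot, this piece is either hyperbolic or Seifert fibered with fiber slope $n\mu+\lambda$, $n\ne0$. See [Bu].

Write $Y_K=S^3_0(K\#K^r)=X_K\cup X_K$. Both copies of $X_K$ have their standard orientation in $Y_K$. The knot $K\#K^r$ depends only on the unoriented prime summands of $K$, which proves one direction.

Conversely, a diffeomorphism of moduli spaces extends over their ends to a homeomorphism $Y_K\to Y_{K'}$. Replacing $K'$ by its mirror image if necessary, we may assume that it preserves orientation.

If $K$ is the unknot, then $Y_K=S^1\times S^2$. Otherwise $Y_K$ is irreducible, and there are two cases.

- If $K$ is prime, the gluing sends $n\mu+\lambda$ to $-n\mu+\lambda$, so no Seifert fibrations match across $\partial X_K$. The JSJ tree of $Y_K$ consists of two copies of the rooted tree, with their roots joined by an edge. The center of the tree is the midpoint of this edge. Cutting there gives two copies of $X_K$.
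- If $K$ is composite, the two root pieces merge. The center of the tree is the resulting vertex. Removing this piece leaves two copies of the exterior of each prime summand.

A homeomorphism preserves the JSJ decomposition up to isotopy, and hence the center of the tree. So it matches the exteriors of the prime summands of $K$ with those of $K'$, preserving orientation. The corollary follows from [GL]. ∎
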